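\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbf R}\def\Z{\mathbf Z}\def\E{\mathbf E}\def\P{\mathbf P}
\def\D{\mathcal D}\def\F{\mathcal F}
\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\diag{\operatorname{diag}}\def\Gr{\mathrm{Gr}_{>0}}

\title[Non-crossing polymers on a cylinder]{Free energy fluctuations of non-crossing directed polymers on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the fluctuations of the free energy of $k$ non-crossing continuum directed polymers on a cylinder of circumference $L$, for every $k\ge1$ and $L>0$. They are Gaussian, and their variance is given exactly by integrals of $GL_{2k}(\R)$ Whittaker functions over the diagonal torus of the symplectic group. For $k=1$ this is the formula of Brunet and Derrida.

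As $L\to\infty$, the variance per unit time is asymptotic to $m_k/(2\sqrt L)$, where $m_k$ is the expected sum of the singular values of a $k\times k$ complex Gaussian matrix.

The main step is to find the distribution of the pairing between two independent random points of the totally positive Grassmannian. An appendix compares the answer with a product formula for Schur functions.
\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns several directed polymers that live on a cylinder, share one random environment, and may not cross. Our object is the variance of their free energy.

Fix $k\ge1$ and $L>0$, and let $\eta$ be space-time white noise on $\R\times(\R/L\Z)$. Let $Z_{s,t}(x,y)$ be the propagator of the stochastic heat equation
$$\partial_tZ=\tfrac12\partial_x^2Z+\eta Z,\qquad Z(x+L)=(-1)^{k-1}Z(x).$$
The partition function of $k$ non-crossing polymers is
$$K_{s,t}(x,y)=\det[Z_{s,t}(x_i,y_j)]_{i,j=1}^k,$$
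where $x,y$ lie in $\Omega=\{0\le x_1<\dots<x_k<L\}$. The sign in the boundary condition gives all windings positive weight. For nonzero, nonnegative $f,g\in L^2(\Omega)$, the free energy is $\log\langle f,K_{0,t}\,g\rangle$.

Much is known when $k=1$. Brunet and Derrida \cite{BD} computed cumulants by the replica method. Gu and Komorowski \cite{GK} proved a central limit theorem. The variance was expressed through Brownian bridges, and shown to be of order $L^{-1/2}$, by Dunlap, Gu and Komorowski \cite{DGK}. In the physics literature, Emig and Kardar \cite{EK} have treated lines at positive density, and De Luca and Le Doussal \cite{DL} have recently studied the case $k=2$. (We have not compared our formula with theirs.) We know of no rigorous evaluation of the variance for any $k\ge2$, and of no formula for it when $k\ge3$.

Here we settle the problem for all $k$ and $L$. Let $\Psi_\lambda$ be the Whittaker function on $GL_{2k}(\R)$ and $s(y)$ the Sklyanin density, both recalled in Section 1.1. Put
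$$\vartheta_L(x)=\int_{\R^{2k}}e^{-L|y|^2/2}\,\Psi_{-iy}(x)\,s(y)\,dy.$$
For $\xi\in(\R_+)^k$ write $\hat\xi=(\xi_1,\dots,\xi_k,\xi_k^{-1},\dots,\xi_1^{-1})$ and $d^\times\xi=\prod d\xi_r/\xi_r$, and define
\begin{equation}\label{G}
G(L)=\frac{\int_{(\R_+)^k}\log(\xi_1\cdots\xi_k)\,\vartheta_L(\hat\xi)\,e^{-2/\xi_k}\,d^\times\xi}
{\int_{(\R_+)^k}\vartheta_L(\hat\xi)\,e^{-2/\xi_k}\,d^\times\xi}.
\end{equation}
We prove (Theorem \ref{main}) that the free energy obeys a central limit theorem, with variance per unit time
$$\sigma_k^2(L)=G'(L).$$
We deduce (Theorem \ref{large}) that $\sigma_k^2(L)\sim m_k/(2\sqrt L)$ as $L\to\infty$, with an explicit constant $m_k$. For example,
$$\sigma_1^2(L)\sim\frac{\sqrt\pi}{4\sqrt L},\qquad \sigma_2^2(L)\sim\frac{11\sqrt\pi}{16\sqrt L}.$$

As in the work of Corwin, Gu and Sorensen \cite{CGS}, we pass through the periodic O'Connell--Yor polymer. There the span of $k$ solutions is a diffusion on the positive Grassmannian. We show that the variance is the derivative in $L$ of a static quantity, the expected logarithm of the pairing between two independent stationary planes. We compute the law of this pairing by multiplying two totally positive matrices. That step draws on the unipotent crystals of Berenstein and Kazhdan \cite{BK}, and on Frieden's realization of them by Grassmannians \cite{Fr}.

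Section 1 collects formulas for Whittaker functions and triangular matrices. Section 2 finds the law of the pairing. Section 3 applies it to polymers. Throughout, $N=2k$ and $n>N$.

\section{Whittaker functions and triangular matrices}

We begin with some facts from \cite{OSZ}, and then interpret the integrands that occur there in terms of matrices.

\subsection{Patterns and Whittaker functions}
A \emph{pattern} of height $m\ge N$ is an array $P=(z_{j,r})$ of positive numbers, where $1\le j\le m$ and $1\le r\le\min(j,N)$. Its \emph{shape} is the row $j=m$. With absent entries read as $0$, put
$$\F_c(P)=\frac{c}{z_{N,N}}+\sum_{j,r}\frac{z_{j-1,r}+z_{j+1,r+1}}{z_{j,r}}.$$
Let $dP=\prod_{j<m}\prod_r dz_{j,r}/z_{j,r}$, and let $\pi_j=\prod_rz_{j,r}$, $\pi_0=1$. Integrating over patterns of shape $x$, we define
$$\Psi_\lambda(x)=\int_{\text{height }N}\prod_{j=1}^N\Bigl(\frac{\pi_{j-1}}{\pi_j}\Bigr)^{\lambda_j}e^{-\F_0(P)}\,dP,
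\qquad\Theta_n(x)=\int_{\text{height }n}e^{-\F_1(P)}\,dP.$$
The transform $f\mapsto\int f\,\Psi_{iy}\,d^\times x$ is an isometry of $L^2(d^\times x)$ onto the symmetric functions in $L^2(s(y)dy)$, where
$$s(y)=\frac1{(2\pi)^NN!}\prod_{a\ne b}\Gamma(iy_a-iy_b)^{-1};$$
see \cite[\S2]{OSZ}. We need the extension \cite[Corollary 3.5]{OSZ} of Stade's formula \cite{St}, and the Pieri rule \cite{KL}:
\begin{align}
\int\Theta_n(x)\Psi_\lambda(x)\,d^\times x&=\prod_a\Gamma(\lambda_a)^n\qquad(\operatorname{Re}\lambda_a>0),\label{cauchy}\\
x_1\Psi_\lambda(x)&=\sum_a\Psi_{\lambda-\mathbf e_a}(x)\prod_{b\ne a}(\lambda_b-\lambda_a)^{-1}.\label{pieri}
\end{align}
We also have, with $d=N(N-1)/2$,
\begin{equation}\label{bound}
|\Psi_{iy}(x)|\le\Psi_0(x)\le C(1+|\log x|)^d\exp\Bigl(-\sum_{r<N}\sqrt{x_{r+1}/x_r}\Bigr).
\end{equation}
Indeed, the last two rows give $\F_0\ge2\sum\sqrt{x_{r+1}/x_r}$. Moreover, each entry is joined to the shape, from above and from below, by a chain of terms of $\F_0$. Hence $|\log z_{j,r}|\le|\log x|+N\log(1+\F_0)$, which bounds $\int e^{-\F_0/2}dP$.

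\subsection{An approximation to $G$}
Put $\kappa=n/L$. Let $G_n(L)$ be defined by (\ref{G}), with $\Theta_n(\kappa^{-n}\hat\xi)$ in place of $\vartheta_L(\hat\xi)$.

\begin{prop}\label{limit}
The integrals in $(\ref{G})$ converge absolutely, the denominator is positive, and $G_n'(L)\to G'(L)$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $\theta=\kappa+\frac12$. The function $(\prod x_r)^{-\theta}\Theta_n(x)$ lies in $L^2$. For height $N$ this follows from Stade's formula, and each further row applies an operator dominated by convolution with $\prod u_r^\theta e^{-u_r}$. So we may invert (\ref{cauchy}). For large $n$ we find that $(\prod x_r)^{-\theta}\Theta_n(\kappa^{-n}x)$ is a positive constant, depending on $n$ and $L$, times
$$\vartheta_{n,L}(x)=\int\prod_a\gamma_n(y_a)\,\Psi_{-iy}(x)\,s(y)\,dy,\qquad
\gamma_n(y)=\Bigl(\frac{\Gamma(\theta+iy)}{\Gamma(\theta)\kappa^{iy}}\Bigr)^n.$$
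Since the entries of $\hat\xi$ have product $1$, we may use $\vartheta_{n,L}$ to compute $G_n$.

By Stirling's formula, $\gamma_n(y)\to e^{-Ly^2/2}$ and $\partial_L\log\gamma_n(y)\to-y^2/2$. On the strip $|\operatorname{Im}y|\le1$ we have, locally uniformly in $L$,
$$|\gamma_n(y)|\le Ce^{-c\min(|y|^2,\,n|y|)},\qquad|\partial_L\log\gamma_n(y)|\le C(1+|y|^2).$$
As $s(y)$ grows at most exponentially, $\vartheta_{n,L}$ and its $L$-derivative converge to those of $\vartheta_L$, and are $O(\Psi_0)$.

Now insert (\ref{pieri}), and shift the $a$th contour in the $a$th term. The denominators cancel against zeros of $s$, so no pole is crossed. We obtain
$$x_1\bigl(|\vartheta_{n,L}(x)|+|\partial_L\vartheta_{n,L}(x)|\bigr)\le C\Psi_0(x).$$
By (\ref{bound}), the function $(1+|\log\xi|)\,\xi_1^{-1}\Psi_0(\hat\xi)e^{-2/\xi_k}$ is integrable, as one sees in the variables $\xi_r/\xi_{r+1}$ and $\xi_k$. Thus dominated convergence applies.

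Finally, $\vartheta_L$ is a nonzero, nonnegative solution of the Toda heat equation
\begin{equation}\label{toda}
\partial_L\vartheta=\Bigl(\frac12\sum_r(x_r\partial_{x_r})^2-\sum_r\frac{x_{r+1}}{x_r}\Bigr)\vartheta,
\end{equation}
so it is strictly positive.
\end{proof}

\subsection{Factorizations of triangular matrices}
Let $U$ be the group of upper unipotent $n\times n$ matrices, and put $\chi(u)=\sum u_{j,j+1}$. Following \cite{BZ}, let $Y_i(b)$ be the identity matrix with the block
$\left(\begin{smallmatrix}1/b&0\\1&b\end{smallmatrix}\right)$ in rows and columns $i,i+1$. For a word $\mathbf i=(i_1,\dots,i_l)$ and $b\in(\R_+)^l$, write $Y_{\mathbf i}(b)=Y_{i_1}(b_1)\cdots Y_{i_l}(b_l)$. If $\mathbf i$ is a reduced word for a permutation $\tau$, then $Y_{\mathbf i}(b)\in U\bar\tau U$, where $\bar\tau$ is the corresponding product of blocks $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

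\begin{lem}\label{reduce}
For every word $\mathbf i$ of length $l$ there is a permutation $\tau$ with the following property. For any reduced word $\mathbf j$ of $\tau$, there is a Haar measure preserving bijection $b\mapsto(c,q)$ from $(\R_+)^l$ onto $(\R_+)^{\ell(\tau)}\times(\R_+)^{l-\ell(\tau)}$ such that
$$Y_{\mathbf i}(b)=Y_{\mathbf j}(c)\,\delta(q),$$
where $\delta$ is a continuous homomorphism to the positive diagonal matrices.
\end{lem}

\begin{proof}
Matrix multiplication gives, for diagonal $\delta$,
\begin{align*}
Y_i(a)Y_{i+1}(b)Y_i(c)&=Y_{i+1}\Bigl(\frac{bc}{b+ac}\Bigr)Y_i(ac)\,Y_{i+1}\Bigl(\frac{b+ac}c\Bigr),\\
\delta\,Y_i(b)&=Y_i(b\,\delta_{i+1}/\delta_i)\,s_i(\delta),\\
Y_i(a)Y_i(b)&=Y_i(abq)\diag(\dots,1,q,q^{-1},1,\dots),\qquad q=a+1/b.
\end{align*}
Each of these changes of variable is bijective and preserves Haar measure. The first, with the commutation of distant factors, lets us change reduced words. Now add one letter $i$ at a time, moving the diagonal factor to the right by the second relation. If the word ceases to be reduced, choose for the previous permutation a reduced word ending in $i$, and use the third relation.
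\end{proof}

Put $\epsilon=(-1)^k$. For $x\in(\R_+)^N$, let $A_x$ be the antidiagonal matrix with entry $(-1)^{r-1}x_r$ in column $r$, and let
$$S=\begin{pmatrix}0&\epsilon1_{n-k}\\1_k&0\end{pmatrix},\qquad
T_x=\begin{pmatrix}0&1_{n-N}\\A_x&0\end{pmatrix}.$$
If $R$ is $S$ or $T_x$, and $uR=Ru'$ with $u,u'\in U$, then $\chi(u)=\chi(u')$. We may therefore define the decoration of \cite{BK} by
$$\D(uRu')=\chi(u)+\chi(u').$$

For a set $I$ of rows, let $\Delta_I$ be the minor with those rows and the first $|I|$ columns. Write $\Delta_j^r=\Delta_{[j-r+1,j]}$ and $\Delta^0_j=1$. We will use Neville elimination, whose $r$th step clears column $r$ below the diagonal by subtracting from each row a multiple of the row above. The entry $(j,r)$ just before that step is $\Delta_j^r/\Delta_{j-1}^{r-1}$, and the multipliers are ratios of consecutive such entries. Since
$\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)=Y_1(m)\diag(m,m^{-1})$,
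the multipliers and the final diagonal differ by a monomial change of variables from the parameters of a factorization $Y_{\mathbf i}(b)\delta$.

\begin{lem}\label{pattern}
Let $\mathbf j=(n-1,\dots,1;\ n-1,\dots,2;\ \dots;\ n-1,\dots,N)$, and let
$$M=Y_{\mathbf j}(c)\diag(x,1,\dots,1)\in UT_xU.$$
Put $z_{j,r}=\Delta_j^r(M)/\Delta_j^{r-1}(M)$. Then $(c,x)\mapsto P=(z_{j,r})$ is a monomial bijection onto the patterns of height $n$, the shape of $P$ is $x$, and $\D(M)=\F_1(P)$.
\end{lem}

\begin{proof}
The word $\mathbf j$ is that of the first $N$ steps of Neville elimination, so the $z_{j,r}$ are monomials in $(c,x)$. The minors $\Delta_n^r$ are invariant under $U\times U$, so the shape is $x$.

Write $M=uT_xu'$, with the lower right $(n-N)\times(n-N)$ block of $u'$ equal to $1$. Row $N+j$ of the lower triangular matrix $M^{-1}$ is then row $j$ of $u^{-1}$. It is therefore supported on $[j,j+N]$ and begins with $1,-u_{j,j+1}$. It also annihilates the first $N$ columns of $M$. Since $P$ determines those columns, it determines these rows, and hence $M$. A count of dimensions gives bijectivity.

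Put $\rho_{j,r}=\Delta_{\{j\}\cup[j+2,j+r]}/\Delta_{j+r}^r$ and $\rho_{j,0}=0$. Then $u_{j,j+1}=\rho_{j,\min(N,n-j)}$. For $j\le n-N$ this is Cramer's rule, and for larger $j$ it is read off from the last $n-j$ columns of $u$. The three-term Pl\"ucker relation gives
$$\rho_{j,r}-\rho_{j,r-1}=z_{j+r-1,r}/z_{j+r,r}.$$
Thus $\chi(u)=\sum z_{j-1,r}/z_{j,r}$.

Next, let $\rho'_{j,r}\Delta_j^r$ be the minor obtained from $\Delta_j^r$ on replacing column $r$ by column $r+1$. For $r\le N$ we have $u'_{r,r+1}=\rho'_{n,r}$ and $\rho'_{r,r}=0$. The Desnanot--Jacobi identity gives
$$\rho'_{j+1,r}-\rho'_{j,r}=\frac{\Delta_{j+1}^{r+1}}{\Delta_{j+1}^r}\cdot\frac1{z_{j,r}}.$$
For $r<N$ this is $z_{j+1,r+1}/z_{j,r}$. For $r=N$ the first factor is row $j+1$ of $M^{-1}$ times column $N+1$ of $M$, because $N$ is even. It is thus $1$ for $j=N$ and $0$ otherwise. So $\chi(u')$ supplies the remaining terms of $\F_1(P)$.
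\end{proof}

\section{The pairing of two positive planes}

Here we introduce a probability measure on the positive Grassmannian, and find the law of the pairing between two independent samples from it.

\subsection{A measure on the positive Grassmannian}
Extend vectors in $\R^n$ to sequences by $Z_{j+n}=(-1)^{k-1}Z_j$. Let $\Gr$ be the set of $k$-planes whose Pl\"ucker coordinates $p_I$, indexed by $k$-subsets of $\Z/n\Z$, are all positive. Let $h_j$ and $e_j$ be the vector fields generated by $Z_j\mapsto e^tZ_j$ and $Z_j\mapsto Z_j+tZ_{j-1}$. Thus $e_jp_I$ is obtained on replacing $j$ by $j-1$ in $I$, and vanishes if this is impossible. Put
$$p_j=p_{[j,j+k-1]},\qquad W_j=\frac{e_jp_j}{p_j},\qquad W=\sum_{j=1}^nW_j.$$
This $W$ is the superpotential of Marsh and Rietsch \cite{MR}.

Normalize $p_{n-k+1}=1$. We use the following standard facts \cite{MR,Po}.
\begin{itemize}
\item[(a)] The $k(n-k)$ minors $p_{[j-r+1,j]\cup[n-k+r+1,n]}$, with $1\le r\le k$ and $r\le j<n-k+r$, identify $\Gr$ with $(\R_+)^{k(n-k)}$.
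\item[(b)] Haar measure $\omega$ in these coordinates is Lebesgue measure in the affine chart, divided by $p_1\cdots p_n$.
\item[(c)] At each boundary point of $\Gr$, some $p_j$ vanishes.
\end{itemize}
By (b), $\omega$ is invariant under rotation of the indices, $\operatorname{div}h_j=0$, and $\operatorname{div}e_j=-W_j$.

By (c), the flow of $-e_j$ stays in $\Gr$ until time $1/W_j$. Hence $e_jp_I\le W_jp_I$ for all $I$. Moving indices around the circle, we conclude that
\begin{equation}\label{coercive}
|\log(p_I/p_J)|\le C_n\log(2+W)\qquad\text{for all }I,J.
\end{equation}
So $e^{-\kappa W}\omega$ has finite mass, and we let $\mu$ be its normalization. The functions $W$ and $\log(p_I/p_J)$ have all moments under $\mu$.

\subsection{The law of the pairing}
For $v,v'\in\Gr$ put
$$[v',v]=\sum_Ip_{n+1-I}(v')\,p_I(v).$$

\begin{thm}\label{pairing}
Let $v,v'$ be independent with law $\mu$, normalized by $p_{n-k+1}=1$. Then $[v',v]$ has the law of $\kappa^{k^2}\xi_1\cdots\xi_k$, where $\xi$ has law proportional to
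$$\Theta_n(\kappa^{-n}\hat\xi)\,e^{-2/\xi_k}\,d^\times\xi.$$
In particular, $\E\log[v',v]=k^2\log\kappa+G_n(L)$.
\end{thm}

\begin{proof}
Let $\phi_j\in v$ be the sequence that vanishes at $j-k+1,\dots,j-1$ and equals $1$ at $j+n-k$. As in \cite{Fr}, let $M(v)$ be the lower triangular part of the matrix $(\phi_j(i))_{i,j=1}^n$. Its first $k$ columns are $\phi_1,\dots,\phi_k$, and their bottom block $C$ is upper unipotent. So the minors $\Delta_j^r(M(v))$ are the coordinates in (a).

\medskip\noindent{\bf Claim 1.} {\it We have $M(v)\in USU$ and $\D(M(v))=W(v)$. Further, $M(v)=Y_{\mathbf i}(b)$ for a fixed word $\mathbf i$ of length $k(n-k)$, and $v\mapsto b$ carries $\omega$ to a Haar measure.}

\medskip\noindent{\it Proof of Claim.} Write $M(v)=\left(\begin{smallmatrix}A&A'\\C&D\end{smallmatrix}\right)$. The full matrix $(\phi_j(i))$ is obtained by adding $-\epsilon C'$ to $A'$, where $C'$ is upper unipotent with $C'_{i,l}=\phi_{k+l}(i+n)$ for $i\le l$. It has rank $k$, so $A'-AC^{-1}D=\epsilon C'$. Therefore
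$$M(v)=\begin{pmatrix}1&AC^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&\epsilon C'\\C&0\end{pmatrix}\begin{pmatrix}1&C^{-1}D\\0&1\end{pmatrix},$$
and
$$\D(M(v))=A_{n-k,1}+\chi(C)+D_{k,1}+\chi(C')=\sum_{j=1}^n\phi_j(j+n-k-1).$$
By Cramer's rule, the $j$th term is $W_{j-k}$.

Now perform $k$ steps of Neville elimination, the $r$th acting on rows $r+1,\dots,n-k+r$. Row $i>k$ is replaced by a combination of rows $i-k,\dots,i$ that annihilates $v$. For $l<i$, column $l$ of $M(v)$ agrees with $\phi_l$ on those rows. The outcome is thus diagonal, with entries $\phi_j(j)=p_{j-k+1}/p_{j-k}$. Hence $M(v)=Y_{\mathbf i}(b)\delta$, where
$$\mathbf i=(n-k,\dots,1;\ n-k+1,\dots,2;\ \dots;\ n-1,\dots,k)$$
and $b,\delta$ are monomials in the coordinates (a). This word is reduced and $Y_{\mathbf i}(b)\in USU$, so $\delta=1$. The monomial map $v\mapsto b$ is injective, and so bijective. The claim follows.

\medskip
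Let $\iota$ denote reflection of a matrix in its antidiagonal. It reverses products, preserves $U$, $\chi$ and $S$, and takes $Y_i(b)$ to $Y_{n-i}(1/b)$. Put $M=\iota(M(v'))\,M(v)$. By the Cauchy--Binet formula, $\Delta_n^k(M)=[v',v]$. Also $\Delta_n^r(M)>0$ for $r\le k$, since all terms of its expansion are nonnegative and the one indexed by $[k+1,k+r]$ is positive.

\medskip\noindent{\bf Claim 2.} {\it We have $M\in UT_xU$, where $x_{N+1-r}=1/x_r$ for all $r$, and}
$$W(v)+W(v')=\D(M)+2/x_k.$$

\noindent{\it Proof of Claim.} By Claim 1, $M=u_1SuSu_2$, with $\chi(u_1uu_2)=W(v)+W(v')$. We can factor $u=a(1+B)a'$, where $a,a'\in U$ are block diagonal of types $(k,n-k)$ and $(n-k,k)$, and $B$ is supported on the upper right $k\times k$ corner. The factors $a,a'$ pass outward through $S$ with no change in $\chi$. So we may assume that $u=1+B$. Then $\chi(u)=0$, and
$$SuS=\begin{pmatrix}0&1_{n-N}\\\Sigma&0\end{pmatrix},\qquad
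\Sigma=\begin{pmatrix}\epsilon1_k&0\\B&\epsilon1_k\end{pmatrix}.$$
The lower left minors of $B$ are the positive numbers $\Delta_n^r(M)$. After conjugating $u$ by unipotent matrices in its two corner diagonal blocks, we may thus assume that $B$ is antidiagonal, with entry $b_r=(-1)^{r-1}x_r$ in column $r$ and $x_r>0$. Now $\Sigma$ is the direct sum, over the pairs of indices $(r,N+1-r)$, of
$$\begin{pmatrix}\epsilon&0\\b_r&\epsilon\end{pmatrix}
=\begin{pmatrix}1&\epsilon/b_r\\0&1\end{pmatrix}\begin{pmatrix}0&-1/b_r\\b_r&0\end{pmatrix}\begin{pmatrix}1&\epsilon/b_r\\0&1\end{pmatrix}.$$
This gives $x_{N+1-r}=1/x_r$. Only the pair $(k,k+1)$ contributes to $\chi$, and it contributes $2\epsilon/b_k=-2/x_k$. The claim is proved.

\medskip
By Claim 1, $M$ is a product of $2k(n-k)$ matrices $Y_i(b)$, and $\omega\otimes\omega$ is a Haar measure on their parameters. Apply Lemma \ref{reduce}. By Claim 2, the permutation is that of $T_x$, so we may take the word $\mathbf j$ of Lemma \ref{pattern}. Its length is $2kn-k(2k+1)$. Hence $q\in(\R_+)^k$ and $\delta(q)=\diag(x,1,\dots,1)$.

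The density $e^{-\kappa W(v)-\kappa W(v')}$ depends only on $M$ and has finite integral. So the homomorphism $\delta$ has trivial kernel, and $q\mapsto(x_1,\dots,x_k)$ is an automorphism. By Lemma \ref{pattern}, the image of $\mu\otimes\mu$ is therefore proportional to
$$e^{-\kappa\F_1(P)-2\kappa/x_k}\,dP\,\frac{dx_1}{x_1}\cdots\frac{dx_k}{x_k},$$
and $[v',v]=x_1\cdots x_k$. Finally, substitute $z_{j,r}\to\kappa^{j+N+1-2r}z_{j,r}$, which turns $\kappa\F_1$ into $\F_1$, and put $x_r=\kappa^{N+1-2r}\xi_r$.
\end{proof}

\section{Fluctuations of the free energy}

We first prove a central limit theorem, with estimates uniform in a lattice approximation. We then compute the variance on the lattice by Theorem \ref{pairing}, and pass to the limit. Until Section 3.4, $L$ is fixed, $n$ is large, and constants do not depend on $n$.

\subsection{The semi-discrete polymer}
With independent Brownian motions $B_1,\dots,B_n$, consider
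$$dZ_j=\kappa^2(Z_{j-1}-Z_j)\,dt+\sqrt\kappa\,Z_j\,dB_j,\qquad Z_0=(-1)^{k-1}Z_n.$$
Let $K^n_{s,t}$ be the $k$th exterior power of the propagator. Pl\"ucker coordinates evolve by
\begin{equation}\label{sde}
dp_I=\kappa^2\Bigl(\sum_je_jp_I-kp_I\Bigr)dt+\sqrt\kappa\,p_I\sum_{i\in I}dB_i.
\end{equation}
By the Feynman--Kac formula, $K^n$ is the partition function of $k$ non-colliding Poisson walks on $\Z/n\Z$. In particular it preserves $\Gr$.

Identify site $j$ at time $t$ with the interval $[(j-1)/\kappa,j/\kappa)-\kappa t$, and let $dB_j/dt$ be $\sqrt\kappa$ times the integral of $\eta$ over this interval. Then
\begin{equation}\label{conv}
K^n_{s,t}\to K_{s,t}\quad\text{in Hilbert--Schmidt norm, in probability.}
\end{equation}
This is the usual intermediate disorder limit (compare \cite{Ni}). The two one-particle propagators have chaos expansions in $\eta$, whose kernels are products of Poisson kernels and of heat kernels respectively. By the local limit theorem, the Poisson kernel over a time $u>0$ tends to the heat kernel in $L^2$, uniformly in its starting point. Both have squared norm at most $C(1+u^{-1/2})$. So the $m$th terms converge, and their squared norms are at most $C^{m+1}/\Gamma((m+1)/2)$, with $C$ depending on $t-s$. Summing over $m$ and taking exterior powers gives (\ref{conv}).

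Let $\Phi$ be the unit vector proportional to $\prod_{a<b}\sin(\pi(x_b-x_a)/n)$. In the continuum we use the same letter, with $L$ in place of $n$.

\begin{prop}\label{block}
There are $t_0$ and $C$ such that, for $t\in[t_0,2t_0]$ and all nonzero $f,g\ge0$,
$$\E\Bigl|\log\frac{\langle f,K^n_{0,t}\,g\rangle}{\langle f,\Phi\rangle\langle\Phi,g\rangle}\Bigr|^4\le C.$$
The same holds for $K_{0,t}$.
\end{prop}

\begin{proof}
By (\ref{conv}) and Fatou's lemma, it suffices to treat $K^n$.

We begin with the first moment. The matrix $\E K^n_{0,t}$ is diagonalized by the normalized determinants $\Phi_{\mathbf m}\propto\det(e^{2\pi im_ax_b/n})$, where $m_a\in\Z+\frac{k-1}2$ and $-n/2<m_a\le n/2$. The eigenvalues are $e^{t\varepsilon(\mathbf m)}$, with $\varepsilon(\mathbf m)=\kappa^2\sum_a(e^{-2\pi im_a/n}-1)$. The $k$ central frequencies give $\Phi$, with $\varepsilon=\varepsilon_0$ real and bounded. All other choices have $\operatorname{Re}\varepsilon(\mathbf m)\le\varepsilon_0-c(1+|\mathbf m|^2)$. Since $|\Phi_{\mathbf m}|/\Phi$ is the modulus of a character of $U(k)$, it is at most polynomial in $\mathbf m$. So for a suitable $t_0$,
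\begin{equation}\label{mean}
\tfrac12\Phi(x)\Phi(y)\le e^{-t\varepsilon_0}\,\E K^n_{0,t}(x,y)\le2\Phi(x)\Phi(y)\qquad(t\ge t_0/2).
\end{equation}

For the second moment, let $X$ be the Doob transform by $\Phi$ of the non-colliding walks. Its stationary law is $\Phi^2$, and its total jump rate is the constant $k\kappa^2+\varepsilon_0$. At each jump, any unblocked particle is chosen with probability at least $2^{1-k}/k$. Hence a particle leaves its site within $k$ jumps with probability bounded below. During $n$ consecutive jumps each particle visits a given site $j$ at most twice, so $j$ is occupied for $O(1)$ of them on average. The number of jumps by time $t$ is an independent Poisson variable, whose law is unimodal with maximum $O(\kappa^{-1}t^{-1/2})$. Summing over blocks of $n$ jumps, we get
$$\P(j\in X_t)\le C\kappa^{-1}(1+t^{-1/2})$$
from any initial state.

Let $X'$ be an independent copy, and put $V_t=\kappa\,\#(X_t\cap X'_t)$. Then $\E V_t\le C(1+t^{-1/2})$. By Khasminskii's lemma, $\E\exp(2\int_0^{t_0}V_t\,dt)\le C$, uniformly in the initial states. By Cauchy--Schwarz and (\ref{mean}), the Feynman--Kac operator with potential $V$ and duration $t/2$ is bounded from $L^2(\Phi^2\otimes\Phi^2)$ to $L^\infty$. So is its adjoint, which is its mirror image. The operator of duration $t$ therefore has a bounded kernel, which says that
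$$\E K^n_{0,t}(x,y)^2\le C\,\Phi(x)^2\Phi(y)^2.$$

Let $Y$ be the logarithm in the statement. We now have $\E e^Y\ge c$ and $\E e^{2Y}\le C$. This controls the upper tail. With the Paley--Zygmund inequality, it also gives constants $a,p>0$ such that $\P(Y\le-a)\le1-p$ and $\P(Y\le a)\ge1-p/2$. For the lower tail we argue as in \cite{PV}. The function $Y$ is convex in the Brownian paths. By Ehrhard's inequality \cite{Eh}, the standard normal quantile of $\P(Y\le u)$ is then concave in $u$. Its slope to the left of $-a$ is thus bounded below by a positive constant, so the lower tail is uniformly Gaussian.
\end{proof}

\subsection{The central limit theorem}
Write $F_{s,t}=\log\langle\Phi,K_{s,t}\Phi\rangle$, and define $F^n_{s,t}$ similarly. Let $O(1)$ denote a random variable bounded in $L^4$. We apply Proposition \ref{block} to one time interval, conditionally on the noise outside it. In both models this gives, for $s,t\ge t_0$,
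\begin{align}
F_{0,s+t_0+t}&=F_{0,s}+F_{s+t_0,s+t_0+t}+O(1),\label{add}\\
\log\langle f,K_{0,t+2t_0}\,g\rangle&=F_{t_0,t_0+t}+\log\bigl(\langle f,\Phi\rangle\langle\Phi,g\rangle\bigr)+O(1).\label{ends}
\end{align}
It also shows that $F_{0,t}=O(1)$ for $t$ in any bounded subset of $[t_0,\infty)$.

\begin{prop}\label{clt}
There is $\sigma\ge0$ such that $(F_{0,t}-\E F_{0,t})/\sqrt t$ tends to $N(0,\sigma^2)$ in the quadratic Wasserstein distance $d_2$. The same holds for $F^n$, with a constant $\sigma_{(n)}$, and $\sigma_{(n)}\to\sigma$.
\end{prop}

\begin{proof}
We use dyadic splitting, as in \cite{MS}. For $t\ge2t_0$, let $\nu_t$ be the centered law of $F_{0,t-t_0}$, and let $t\,a(t)^2$ be its variance. By (\ref{add}), $d_2(\nu_{s+t},\nu_s*\nu_t)\le C$.

Fix $u\ge2t_0$. Divide $t$ into $m=\lfloor t/u\rfloor$ pieces, all of length $u$ except for one of length in $[u,2u)$. Separate the pieces by repeated halving. For centered laws $d_2^2$ is subadditive under convolution, so round $i=0,1,\dots$ costs at most $C2^{i/2}$. The total cost is at most $4C\sqrt m$. By the classical central limit theorem, the law $\nu_t$ rescaled by $\sqrt t$ lies within $4C/\sqrt u+o(1)$ of $N(0,a(u)^2)$.

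It follows that $a(u)$ has a limit $\sigma$, that $|a(u)-\sigma|\le4C/\sqrt u$, and that the stated convergence holds. The same argument applies to $F^n$, with the same $C$. For fixed $u$, the variances converge as $n\to\infty$, by (\ref{conv}) and the $L^4$ bound. Hence $\sigma_{(n)}\to\sigma$.
\end{proof}

\subsection{Evaluation of the variance}

\begin{lem}\label{stat}
The measure $\mu$ is stationary for the diffusion that $(\ref{sde})$ induces on $\Gr$.
\end{lem}

\begin{proof}
The generator is $\kappa\mathcal L$, where $\mathcal L=\frac12\sum h_j^2+\kappa\sum e_j$. We have $h_jW=W_{j+1}-W_j$ and $\sum h_j^2W=2W$. Taking adjoints with respect to $\omega$, we find that the terms linear in $\kappa$ cancel, and
$$e^{\kappa W}\mathcal L^*e^{-\kappa W}=\kappa^2\Bigl(\sum_jW_j^2-\sum_jW_jW_{j+1}+\sum_{j,l}e_lW_j\Bigr).$$
Now $e_jW_j=-W_j^2$, and $e_lW_j=0$ unless $l-j\in\{0,\pm1\}$. The three-term Pl\"ucker relation gives $e_jW_{j+1}+e_{j+1}W_j=W_jW_{j+1}$ (for $k=1$ this is immediate). So the right side vanishes. The diffusion has smooth coefficients and never leaves $\Gr$, so Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EtK} yields stationarity.
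\end{proof}

\begin{prop}\label{disc}
We have $\sigma_{(n)}^2=G_n'(L)$.
\end{prop}

\begin{proof}
Put $\bar p=(p_1\cdots p_n)^{1/n}$, and in this proof normalize planes by $\bar p=1$. By rotation invariance of $\mu$, this does not change $\E\log[v',v]$. Let $v_t$ be the diffusion on $\Gr$, let $P_t$ be its semigroup, and put $A_t=\log\bar p(K^n_{0,t}v_0)$. By (\ref{sde}), for some constant $\alpha$,
$$A_t=\alpha t+\int_0^t\varphi(v_r)\,dr+\frac{k\sqrt\kappa}n\sum_jB_j(t),\qquad
\varphi=\frac\kappa L\,(W-\E_\mu W).$$
The last term has variance $k^2t/L$. It is independent of $(v_r)$, which depends only on the differences of the $B_j$. Take $v_0\sim\mu$. Then
$$\log\langle\Phi,K^n_{0,t}v_0\rangle-A_t=\log\langle\Phi,v_t\rangle$$
is stationary and square integrable, by (\ref{coercive}). So (\ref{ends}) gives $\sigma_{(n)}^2=\lim\Var(A_t)/t$.

Define $H(v)=\E\log[v',v]$, the average being over $v'\sim\mu$. Then $H\in L^2(\mu)$. The transpose of $K^n_{0,t}$ has the law of its conjugate by $I\mapsto n+1-I$. Hence, for fixed $v$, Lemma \ref{stat} gives
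$$\E\log[v',K^n_{0,t}v]=\E\log[K^n_{0,t}v',v]=\alpha t+H(v).$$
The left side equals $\E_vA_t+P_tH(v)$. Therefore $\int_0^tP_r\varphi\,dr=H-P_tH$, and
$$\Var\int_0^t\varphi(v_r)\,dr=2\int_0^t\langle\varphi,H-P_rH\rangle_\mu\,dr.$$
The time averages of $P_r\varphi$ tend to $0$. By the mean ergodic theorem, $\varphi$ is orthogonal to the invariant functions, and so the time averages of $\langle\varphi,P_rH\rangle_\mu$ tend to $0$ as well. Thus
\begin{align*}
\sigma_{(n)}^2&=\frac{k^2}L+2\langle\varphi,H\rangle_\mu
=\frac{k^2}L+\frac\kappa L\Cov\bigl(W(v)+W(v'),\,\log[v',v]\bigr)\\
&=\frac{k^2}L-\frac\kappa L\,\frac{\partial}{\partial\kappa}\E\log[v',v].
\end{align*}
At fixed $n$ we have $-(\kappa/L)\partial_\kappa=\partial_L$. Theorem \ref{pairing} now finishes the proof.
\end{proof}

\begin{thm}\label{main}
Let $k\ge1$ and $L>0$, and let $f,g\in L^2(\Omega)$ be nonzero and nonnegative. Put $F_t=\log\langle f,K_{0,t}\,g\rangle$. Then, as $t\to\infty$,
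$$\frac{F_t-\E F_t}{\sqrt t}\Longrightarrow N(0,\sigma_k^2(L)),\qquad\frac{\Var F_t}t\to\sigma_k^2(L),$$
where $\sigma_k^2(L)=G'(L)$ and $G$ is given by $(\ref{G})$.
\end{thm}

\begin{proof}
Combine (\ref{ends}) with Propositions \ref{clt}, \ref{disc} and \ref{limit}.
\end{proof}

\begin{rem}
For $k=1$, Yor's formula \cite{Y} shows that $\int\vartheta_L(\hat\xi)e^{-2\cosh(a)/\xi}\,d^\times\xi$ is proportional to $e^{-a^2/L}$. So if $\mathcal E$ is an independent standard exponential variable, then $\xi\mathcal E$ has the law of $4\sinh^2(\frac12\sqrt{L\mathcal E})$. This gives the variance of \cite{BD}:
$$\sigma_1^2(L)=\frac1{\sqrt L}\int_0^\infty u^2e^{-u^2}\coth\bigl(\tfrac12u\sqrt L\bigr)\,du.$$
\end{rem}

\subsection{The case of large $L$}

\begin{thm}\label{large}
Let $m_k$ be the expected sum of the singular values of a $k\times k$ matrix of independent standard complex Gaussians. Then
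$$\lim_{L\to\infty}\sqrt L\,\sigma_k^2(L)=\frac{m_k}2.$$
\end{thm}

\begin{proof}
For $\tau\in[1,2]$ and $u\in\R^N$, put $Q_L(\tau,u)=L^{(N^2-d)/2}\,\vartheta_{\tau L}(e^{\sqrt Lu})$. Rescale $y$ by $L^{-1/2}$, and the logarithms of the pattern entries by $L^{1/2}$. The pattern integral tends to the integral over the Gelfand--Tsetlin polytope, which is the Harish-Chandra--Itzykson--Zuber determinant. Hence, for $u$ with distinct coordinates,
\begin{equation}\label{Q}
Q_L(\tau,u)\to c\,\tau^{-N^2/2}e^{-|u|^2/2\tau}\prod_{a<b}(u_a-u_b)\cdot1_{\{u_1>\dots>u_N\}}.
\end{equation}
The same rescaling and (\ref{bound}) show that $Q_L$ and $\partial_\tau^2Q_L$ are $O((1+|u|)^d)$ for $L\ge2$.

We need a better bound for $Q_L$. Put $t=\tau L/2$ and $x=e^{\sqrt Lu}$, and write
$$\vartheta_{2t}(x)=\int\mathsf p_t(x,x')\,\vartheta_t(x')\,d^\times x',$$
where $\mathsf p_t$ is the heat kernel of (\ref{toda}). It is at most the free heat kernel. By its spectral expansion, it is also at most $Ct^{-N^2/2}\Psi_0(x)\Psi_0(x')$.

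By O'Connell's theorem \cite[Theorem 3.1]{O}, $\Psi_0\vartheta_t\,d^\times x'$ is a probability measure. Under it, the products $x'_1\cdots x'_r$ have the joint law of the $r$-path partition functions in $N$ Brownian motions $\beta_a$ on $[0,t]$. Thus $|\log x'|\le C(1+\log t+\max_a\sup_{[0,t]}|\beta_a|)$, and so $|\log x'|/\sqrt L$ has uniformly Gaussian tails.

Where $|\log x'|\ge\frac12|\log x|$, use these tails and the second bound on $\mathsf p_t$. Elsewhere use the first bound, with $\vartheta_t\le Ct^{-N^2/2}\Psi_0$. We obtain $Q_L\le Ce^{-c|u|^2}$. Interpolation with the bound on $\partial_\tau^2Q_L$ gives a bound of the same form for $\partial_\tau Q_L$, and shows that (\ref{Q}) may be differentiated in $\tau$.

We can now pass to the limit in $L^{-1/2}G(\tau L)$ and in its $\tau$-derivative. Restricted to $(u_1,\dots,u_k,-u_k,\dots,-u_1)$, the limit in (\ref{Q}) is proportional to
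$$\prod_ru_re^{-u_r^2/\tau}\prod_{r<r'}(u_r^2-u_{r'}^2)^2,\qquad u_1>\dots>u_k>0,$$
and on this region $e^{-2/\xi_k}\to1$. This is the singular value density of $\sqrt\tau$ times a complex Gaussian matrix. So $L^{-1/2}G(\tau L)\to m_k\sqrt\tau$, together with the derivative. Set $\tau=1$.
\end{proof}

In terms of Laguerre polynomials, $m_k=\sum_{j<k}\int_0^\infty\sqrt x\,L_j(x)^2e^{-x}dx$. Thus $m_1=\sqrt\pi/2$ and $m_2=11\sqrt\pi/8$.

\section*{Appendix: Comparison with Schur functions}

The following comparison is not used in the proofs, but it explains the form of Theorem \ref{pairing}. Replace each factor $e^{-z/z'}$ by the condition $\log z\le\log z'$, and integrals by sums. Patterns then become semistandard tableaux, and $\Theta_n$ becomes a Schur function in $n$ variables, all equal to $1$. The Grassmannian corresponds to tableaux of rectangular shape $(a^k)$, and the product of matrices to the product of tableaux. Theorem \ref{pairing} corresponds to the multiplicity-free expansion \cite[Lemma 3.3]{Sta}
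$$s_{(a^k)}^2=\sum_{\lambda_r+\lambda_{2k+1-r}=2a}s_\lambda,$$
where $\lambda$ has at most $2k$ parts. The constraint on $\lambda$ is the counterpart of the symplectic torus, and the inequality $\lambda_k\ge a$ is the counterpart of the factor $e^{-2/\xi_k}$.

\end{document}
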